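\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\uZ}{\underline{\mathbb Z}}
\newcommand{\uN}{\underline{\mathbb N}}
\newcommand{\ZF}{\mathbb Z\mathrm F}
\newcommand{\ZH}{\mathbb Z\mathrm{Hilb}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\fr}{\mathrm{fr}}
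\newcommand{\nr}{\mathrm{nr}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Span}{\mathrm{Span}}
\newcommand{\Cor}{\mathrm{Cor}}
\newcommand{\SH}{\mathsf{SH}}
\newcommand{\DM}{\mathsf{DM}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathscr P}
\newcommand{\cS}{\mathcal S}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\mathrm{GL}}

\title{Unramified cycles and framed motives at the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a field of characteristic $p>0$. We prove that the $p$-local stable
motivic homotopy category of $k$ is obtained from Voevodsky's construction of
motives by admitting only those finite correspondences whose normalization is
\'etale over the source. We also prove that the $p$-local framed motive of a
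smooth scheme is the Suslin complex of its linear framed correspondences,
sheafified for finite \'etale covers. This gives explicit cycle complexes for
$p$-local motivic stable homotopy groups, algebraic cobordism and algebraic
$K$-theory. The field need not be perfect, and the comparison theorems hold over
every noetherian affine base of characteristic $p$.
\end{abstract}

\maketitle

\section*{Introduction}

Voevodsky's category $\DM(k)$ is built from an additive category of algebraic
cycles, and motivic cohomology is the homology of a complex of cycles
\cite{Voe,MVW}. Framed motives \cite{GP} play the same role for the stable motivic
homotopy category $\SH(k)$, but they are spectra rather than complexes. It is a
basic problem of the theory to decide how much of $\SH(k)$ can be described by
cycles and homological algebra alone. The following is known.
\begin{itemize}
\item The complex of linear framed correspondences computes the ordinary homology
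of a framed motive \cite[Theorem 1.2]{GNP}.
\item An Atiyah--Hirzebruch spectral sequence leads from this homology to the
homotopy groups. The two agree in a given range of degrees after finitely many
primes are inverted \cite{Gcomp}.
\item The rational category $\SH(k)_{\mathbb Q}$ can be reconstructed from
additive categories of correspondences \cite{Grat,Gcomp}.
\item In characteristic $p$, framed motives with $p$ inverted are unchanged by
passage to the perfect closure \cite{Gfrob}.
\end{itemize}
We solve the problem at the prime $p$, which is the prime discarded in
\cite{Gfrob}.

Two earlier results concern this prime. Bachmann \cite{Bstrict} proved that the
mapping spectra of $\SH(k)_{(p)}$ are canonically modules over the
Eilenberg--Mac Lane spectrum of $\Z$. Bachmann and Hopkins \cite{BH} computed the
$p$-complete stable stems of $k$, by means of a model for motivic
Eilenberg--Mac Lane spaces which avoids cycles. Thus the existence of an abstract
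linear structure on $\SH(k)_{(p)}$ is not new. Our contribution is to identify
cycles which realize it.

Throughout, $k$ is a field of characteristic $p>0$, and $\Sm/k$ is the category of
smooth separated $k$-schemes of finite type.

\subsection*{Unramified correspondences}
An elementary finite correspondence $Z\subset U\times X$ is \emph{unramified} if
the normalization of $Z$ is \'etale over $U$. These correspondences span an
additive tensor subcategory $\Cor^{\nr}(k)$ of Voevodsky's category $\Cor(k)$
(Lemma~\ref{lem:nr}). Take the derived category of additive presheaves on
$\Cor^{\nr}(k)$, impose Nisnevich descent and $\A^1$-invariance, and invert
$T=\A^1/\mathbb G_m$. We denote the result by $\DM^{\nr}(k)$. The same steps applied to
$\Cor(k)$ give $\DM(k)$.

\begin{introtheorem}[Reconstruction]\label{thm:A}
There is a symmetric monoidal equivalence
\[
 \SH(k)_{(p)}\xrightarrow{\ \simeq\ }\DM^{\nr}(k)_{(p)}
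\]
sending $\Sigma^\infty_TX_+$ to the motive of $X$. It identifies the canonical
functor $\SH(k)_{(p)}\to\DM(k)_{(p)}$ with the functor induced by the inclusion
$\Cor^{\nr}(k)\subset\Cor(k)$.
\end{introtheorem}

At the characteristic, then, stable homotopy theory is itself a theory of motives.
It differs from Voevodsky's theory only by the absence of ramified cycles.

\subsection*{A Hurewicz theorem for framed motives}
Write $a$ for sheafification with respect to finite \'etale covers. For a
connected scheme $U$,
\begin{equation}\label{eq:sheafify}
 (aF)(U)=\Bigl(\varinjlim_VF(V)\Bigr)^{\pi_1(U)},
\end{equation}
where $V$ runs through the pointed connected Galois covers of $U$. Let $\ZF(-,X)$
be the presheaf of stable linear framed correspondences. An element of
$a\ZF(U,X)$ is a Galois invariant integral combination of framed
correspondences defined over a Galois cover of $U$.

\begin{introtheorem}[Hurewicz theorem]\label{thm:B}
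For every $X\in\Sm/k$ and every affine $U\in\Sm/k$, linearization induces a stable
equivalence
\[
 M_{\fr}(X)(U)_{(p)}\xrightarrow{\ \simeq\ }
 a\ZF(\Delta^\bullet\times U,X)\otimes\Z_{(p)}.
\]
\end{introtheorem}

In particular, for every field $k$ of characteristic $p$ and every $n$,
\[
 \pi_{n,0}(\mathbf 1)(k)\otimes\Z_{(p)}\cong
 H_n\bigl(a\ZF(\Delta^\bullet_k,\mathrm{pt})\bigr)\otimes\Z_{(p)}
\]
(Corollary~\ref{cor:stems}). There is no restriction on $n$ in terms of $p$, and
$p=2$ is allowed.

\subsection*{$K$-theory and cobordism}
Let $\ZH(U)$ be the abelian group generated by the closed subschemes of
$\A^\infty_U=\bigcup_n\A^n_U$ that are finite locally free over $U$, modulo the
relations $[Z\sqcup Z']=[Z]+[Z']$. Let $\ZH^{\mathrm{lci}}(U)$ be the analogous
group of finite syntomic subschemes.

\begin{introtheorem}\label{thm:C}
For every regular noetherian $\F_p$-algebra $R$, every field $k$ of characteristic
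$p$ and every $n\geq0$, there are natural isomorphisms
\begin{align*}
 K_n(R)\otimes\Z_{(p)}&\cong H_n\bigl(a\ZH(\Delta^\bullet_R)\bigr)\otimes\Z_{(p)},\\
 \pi_{n,0}(\mathrm{MGL})(k)\otimes\Z_{(p)}&\cong
 H_n\bigl(a\ZH^{\mathrm{lci}}(\Delta^\bullet_k)\bigr)\otimes\Z_{(p)}.
\end{align*}
\end{introtheorem}

The first complex computes the $K$-groups themselves, whereas Bloch's complexes
compute the $E_2$-term of a spectral sequence converging to them.

\subsection*{Method and scope}
All three results follow from Theorem~\ref{thm:hurewicz}. It concerns a presheaf
of spectra $M$ with finite \'etale transfers which, over each connected $U$, is
the equivariant suspension spectrum of a discrete $\pi_1(U)$-set. The theorem says that
$M\to a\pi_0M$ is a $p$-local $\A^1$-equivalence. The case of the unit object,
Proposition~\ref{prop:unit}, should be regarded as a sectionwise form of
Bachmann's theorem \cite{Bstrict}. The idea of deducing strict commutativity from
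finite \'etale transfers and the contractibility of $B\Z/p$ is his. We give a full
proof because we need the statement before any sheafification.
Theorem~\ref{thm:A} also uses his description of $\SH$ by finite \'etale
transfers \cite{BMackey}.

The results are confined to the prime $p$. Theorems~\ref{thm:A} and~\ref{thm:B}
fail at every other prime. Moreover, cancellation fails for unramified
correspondences, so the framings in Theorem~\ref{thm:B} cannot simply be
omitted. See Remarks~\ref{rem:ell} and~\ref{rem:cancel}.

\subsection*{Conventions}
In the body of the paper, $S$ is a connected noetherian affine $\F_p$-scheme. We
write $\Sm$ for the smooth separated $S$-schemes of finite type and
$\Aff\subset\Sm$ for the affine ones. Unadorned products are taken over $S$.
Theorems~\ref{thm:A} and~\ref{thm:B} are proved over $S$. A covering for the finite
\'etale topology is a finite, jointly surjective family of finite \'etale
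morphisms.

We work with $\infty$-categories, and regard abelian groups and complexes as
Eilenberg--Mac Lane spectra. The Suslin complex of a presheaf $F$ is
$C_*F=|F(\Delta^\bullet\times-)|$. A morphism is an \emph{$\A^1$-equivalence} if
$C_*$ makes it a sectionwise equivalence. Such morphisms are closed under
colimits. Hence $F\to G$ is an $\A^1$-equivalence of presheaves of spaces as soon
as $F\times_GU\to U$ is one for every representable $U\to G$.

\subsection*{Organization}
Section~\ref{sec:transfers} proves the general Hurewicz theorem.
Section~\ref{sec:A} proves Theorem~\ref{thm:A}. Section~\ref{sec:B} constructs a
model of framed motives to which the general theorem applies, and deduces
Theorem~\ref{thm:B}. Section~\ref{sec:C} proves Theorem~\ref{thm:C}.

\section{Finite \'etale transfers at the characteristic}\label{sec:transfers}

\subsection{Presheaves with transfers}
Let $\Span$ be the $(2,1)$-category with the same objects as $\Aff$, whose morphisms
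from $U$ to $X$ are the spans $U\leftarrow V\to X$ with $V\to U$ finite \'etale. It
is semiadditive under disjoint union and symmetric monoidal under product
\cite[Appendix C]{BHo}. Let $\cP$ be the $\infty$-category of presheaves of spectra
on $\Span$ that take finite sums to products.

Colimits in $\cP$ are computed sectionwise. The objects $h(X)$, $X\in\Aff$, are
compact generators, where $h(X)(U)$ is the group completion of the symmetric
monoidal groupoid $\Span(U,X)$. Day convolution satisfies
$h(X)\otimes h(Y)=h(X\times Y)$. Its unit is $\cA=h(S)$, the $K$-theory of finite
\'etale covers. The functor $h$ extends by colimits to presheaves of spaces
$\mathcal Y$ on $\Aff$, and we put
\[
 M(\mathcal Y)=\Hom_{\cP}(h(\mathcal Y),M)=\lim_{U\to\mathcal Y}M(U).
\]
Locally constant integer-valued functions, with the usual traces, form an object
$\uZ\in\cP$. The degree of a cover defines $\deg\colon\cA\to\uZ$.

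Put $LM=(C_*M)_{(p)}$. This is the localization of $\cP$ onto its $p$-local
$\A^1$-invariant objects, which we call \emph{local}. As an endofunctor of $\cP$,
it preserves colimits. Its kernel is generated by the cofibers of
$h(X\times\A^1)\to h(X)$ and by the objects $h(X)/\ell$ with $\ell\ne p$ prime. The kernel is therefore a
tensor ideal, and $L$-equivalences are preserved by tensoring with any object.

\subsection{Classifying stacks}
For a finite group $G$, let $BG$ be the presheaf of groupoids of \'etale
$G$-torsors.

\begin{lemma}\label{lem:pgroup}
If $P$ is a finite $p$-group, then $BP\to S$ is an $\A^1$-equivalence of presheaves
on $\Aff$.
\end{lemma}

\begin{proof}
Let $U$ be affine. By the Artin--Schreier sequence, $H^2(U,\Z/p)=0$, and
$(B\Z/p)(U)$ is the action groupoid of $\mathcal O(U)$ acting on itself through
$x\mapsto x^p-x$. Thus $B\Z/p$ is the realization of a simplicial affine space,
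and is $\A^1$-contractible.

For $P\neq1$, choose a central subgroup $C$ of order $p$. The pullback of
$BP\to B(P/C)$ along any $U\to B(P/C)$ is a gerbe banded by $C$. It is trivial
because $H^2(U,\Z/p)=0$, so it is equivalent to $U\times BC$. Hence
$BP\to B(P/C)$ is an $\A^1$-equivalence, and we conclude by induction.
\end{proof}

The group $\pi_0C_*\cA(U)$ is the Grothendieck ring of finite \'etale covers of
$U$, modulo the relations $[V_0]=[V_1]$ for covers $V$ of $U\times\A^1$. By
Lemma~\ref{lem:pgroup}, a cover of degree $d$ whose monodromy group is a $p$-group
has class $d$ in this ring.

\begin{lemma}\label{lem:degree}
Let $U\in\Aff$, and let $f\colon V\to U$ be finite \'etale of constant degree $d$.
Then $[V]=d$ in $\pi_0L\cA(U)$.
\end{lemma}

\begin{proof}
We may assume that $U=\Spec R$ is connected. Let $F$ be the Frobenius of $R$. A
\emph{unit module} is a finitely generated projective $R$-module $E$ with a
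$p$-linear endomorphism whose linearization $F^*E\to E$ is invertible. Its scheme
of fixed points is locally given by equations $x=g\,x^{(p)}$ with $g$ invertible.
So this scheme is finite \'etale, and is a local system of $\F_p$-vector spaces of the same
rank as $E$. The module $E=\mathcal O(V)$, with the $p$th power map, is a unit
module. Its local system is $f_*\F_p$.

Choose $E''$ with $E\oplus E''\cong R^m$ and put $E'=E''\oplus R^m$. Then
\[
 F^*E'\cong F^*E''\oplus E\oplus E''\cong F^*(E''\oplus E)\oplus E''\cong E'.
\]
Thus $E$ is a direct summand, as a unit module, of a free unit module
$E\oplus E'\cong R^n$. Let $g\in\GL_n(R)$ be its matrix. By the Whitehead lemma,
$\operatorname{diag}(g,g^{-1})$ is a product of elementary matrices. Hence there is
$\gamma\in\GL_{2n}(R[t])$ with $\gamma(0)=1$ and
$\gamma(1)=\operatorname{diag}(g,g^{-1})$.

Let $\mathcal T\to U\times\A^1$ be the $\GL_{2n}(\F_p)$-torsor of bases of the
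local system defined by $\gamma$. Let $P\subset\GL_{2n}(\F_p)$ be a Sylow
$p$-subgroup, and put $Y=\mathcal T/P$. The degree $e$ of $Y$ is prime to $p$.
Its fiber $Y_0$ is split, so $[Y_1]=e$ in $\pi_0C_*\cA(U)$.

Over $Y_1$, the local system $f_*\F_p$ is a summand of one with monodromy in $P$.
Therefore the cover $V\times_UY_1\to Y_1$ has $p$-group monodromy on each
component, and its class in $\pi_0C_*\cA(Y_1)$ is $d$. Transferring to $U$ gives
$[V][Y_1]=d[Y_1]$. Hence $e([V]-d)=0$.
\end{proof}

\begin{lemma}\label{lem:BG}
For every finite group $G$, the morphism $h(BG)\to\cA$ is an $L$-equivalence.
\end{lemma}

\begin{proof}
Let $M$ be local, and let $P\subset G$ be a Sylow $p$-subgroup. For $U\to BG$, the
scheme $V_U=U\times_{BG}BP$ is finite \'etale of degree $[G:P]$ over $U$. Pullback
and transfer give maps
\[
 M(U)\longrightarrow M(V_U)\longrightarrow M(U),
\]
natural in $U\to BG$. Their composite is the action of $[V_U]\in\pi_0\cA(U)$. As
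$M$ is local, this action factors through $\pi_0L\cA(U)$. So the composite is an
equivalence by Lemma~\ref{lem:degree}.

The colimit of the $V_U$ is $BP$. Passing to the limit over $U$, we see that
$M(BG)\to M(BP)$ is split injective. The composite $M(S)\to M(BG)\to M(BP)$ is an
equivalence by Lemma~\ref{lem:pgroup}. It follows that both maps in this composite
are equivalences.
\end{proof}

\begin{proposition}\label{prop:unit}
The morphism $\deg\colon\cA\to\uZ$ is an $L$-equivalence.
\end{proposition}

\begin{proof}
Consider presheaves of spaces that take finite sums to products. The forgetful
functor from such presheaves on $\Span$ to such presheaves on $\Aff$ is
conservative and preserves limits and sifted colimits. It is therefore monadic.
Its monad $\mathbb T$ is given by
\begin{equation}\label{eq:monad}
 (\mathbb T\mathcal Y)(U)=\{(V,y): V\to U\text{ finite \'etale},\ y\in\mathcal Y(V)\},
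\end{equation}
where the right hand side means the colimit of $\mathcal Y(V)$ over the groupoid
of finite \'etale $U$-schemes. Indeed, this holds for representable $\mathcal Y$,
and both sides preserve sifted colimits.

Apply the monadic bar resolution to the presheaf $\uN$ of nonnegative locally
constant functions, and then group complete. We obtain
\begin{equation}\label{eq:bar}
 \uZ\simeq\bigl|\,[j]\mapsto h(\mathbb T^j\uN)\,\bigr|\qquad\text{in }\cP.
\end{equation}

For a groupoid $\cG$ with finite automorphism groups, let $B\cG$ be the associated
constant stack for the finite \'etale topology. On connected schemes, it is the
disjoint union of the $B\mathrm{Aut}(x)$ for $x\in\pi_0\cG$. By \eqref{eq:monad},
$\mathbb TB\cG$ is a stack whose objects are locally finite families of objects of
$\cG$. Hence $\mathbb TB\cG=B\cG'$, where $\cG'$ is the free symmetric monoidal
groupoid on $\cG$. By induction, $\mathbb T^j\uN=B\cG_j$ for a groupoid $\cG_j$
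with finite automorphism groups. Put $N_j=\pi_0\cG_j$. Then $N_0=\N$, and
$N_{j+1}$ is the free commutative monoid on the set $N_j$.

Every object of $\cG_j$ gives a morphism $\cA\to h(B\cG_j)$. By
Lemma~\ref{lem:BG}, these morphisms induce an equivalence
\[
 \bigoplus_{N_j}L\cA\xrightarrow{\ \simeq\ }Lh(B\cG_j).
\]
The face of \eqref{eq:bar} given by the counit takes the morphism attached to a
family of objects of $\cG_{j-1}$ to the sum of the morphisms attached to its
members. The other faces come from the evident functors $\cG_j\to\cG_{j-1}$. So for
all $U$ and $t$ there is an isomorphism of chain complexes
\[
 \pi_tLh(\mathbb T^\bullet\uN)(U)\cong\Z[N_\bullet]\otimes\pi_tL\cA(U).
\]
Here $\Z[N_\bullet]$ is the degreewise group completion of the standard simplicial
resolution $N_{\bullet+1}\to\N$ of the commutative monoid $\N$.

A free commutative monoid has the same classifying space as its group completion.
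Therefore $|B\Z[N_\bullet]|\simeq B\N\simeq S^1$. Thus $\Z[N_\bullet]$ is a free
resolution of $\Z$, with $H_0$ generated by the element $1\in N_0$. The spectral
sequence of the realization \eqref{eq:bar} now shows that the morphism
$L\cA\to L\uZ$ attached to $1\in N_0$ is an equivalence. This morphism is
$L(\deg)$.
\end{proof}

\subsection{Permutation presheaves}
Let $M\in\cP$ and $U\in\Aff$. Consider a family $(U_i,x_i)$ of finite \'etale
$U$-schemes and classes $x_i\in\pi_0M(U_i)$. For $N\in\cP$ and $V$ finite \'etale
over $U$, put $V_i=U_i\times_UV$ and define
\begin{equation}\label{eq:theta}
 \theta_N\colon\bigoplus_iN(V_i)\longrightarrow(N\otimes M)(V)
\end{equation}
as follows. On the $i$th summand, take the external product with $x_i$, and then apply
the span $V\leftarrow V_i\to V_i\times U_i$. The map $\theta_N$ is natural in
$N$, and commutes up to homotopy with pullback in $V$.

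\begin{definition}
The family $(U_i,x_i)$ is a \emph{basis} of $M$ over $U$ if $\theta_{\cA}$ is an
equivalence for every finite \'etale $V\to U$. We call $M$ a \emph{permutation
presheaf} if it has a basis over every connected $U$.
\end{definition}

A basis over $U$ pulls back to a basis over every finite \'etale $U$-scheme.

\begin{lemma}\label{lem:tensor}
Every $h(X)$ is a permutation presheaf. If $(U_i,x_i)$ is a basis of $M$ over a
connected scheme $U$, then $\theta_N$ is an equivalence for all $N$ and $V$.
\end{lemma}

\begin{proof}
Both sides of \eqref{eq:theta} preserve colimits in $N$. So it suffices to
treat $N=h(Y)$.

First let $M=h(X)$. The sheaf $\Hom_S(-,X)$ on finite \'etale $U$-schemes
corresponds to a discrete $\pi_1(U)$-set. Its orbits give connected covers $U_i$
and morphisms $x_i\colon U_i\to X$ such that
\begin{equation}\label{eq:orbits}
 \Hom_U\Bigl(V',\coprod_iU_i\Bigr)\xrightarrow{\ \cong\ }\Hom_S(V',X)
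\end{equation}
for all finite \'etale $V'\to U$. Consequently
\[
 \bigoplus_i\Span(U_i\times_UV,Y)\longrightarrow\Span(V,Y\times X)
\]
is an equivalence of symmetric monoidal groupoids. Its group completion is
$\theta_{h(Y)}$. So for this family $\theta_N$ is an equivalence for every $N$. In
particular, the family is a basis. We call it the \emph{orbit basis}.

Now let $M$ and its basis be arbitrary. After pulling back to the components of
$V$, we may assume that $V=U$. Let $(W_j,y_j)$ be the orbit basis of $h(Y)$. Consider
the square
\[
\begin{array}{ccc}
 \bigoplus_{i,j}\cA(U_i\times_UW_j)&\longrightarrow&\bigoplus_jM(W_j)\\[3pt]
 \big\downarrow&&\big\downarrow\\[3pt]
 \bigoplus_ih(Y)(U_i)&\xrightarrow{\ \theta_{h(Y)}\ }&(h(Y)\otimes M)(U).
\end{array}
\]
The horizontal maps are defined by the $x_i$, and the vertical maps by the $y_j$.
The square commutes up to homotopy. Indeed, on the summand $(i,j)$, both composites
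multiply by the pullback of $y_j\otimes x_i$ and then transfer to $U$. The top map is
an equivalence because $(U_i,x_i)$ is a basis. The vertical maps are equivalences
by the first part of the proof. Hence the bottom map is an equivalence.
\end{proof}

\begin{theorem}\label{thm:hurewicz}
Let $M$ be a permutation presheaf.
\begin{enumerate}
\item The object $\uZ\otimes M$ is discrete, and the map $M\to\uZ\otimes M$
identifies it with $a\pi_0M$.
\item The map $M\to a\pi_0M$ is an $L$-equivalence. That is, for all $U\in\Aff$,
\[
 |M(\Delta^\bullet\times U)|_{(p)}\xrightarrow{\ \simeq\ }
 (a\pi_0M)(\Delta^\bullet\times U)\otimes\Z_{(p)}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Choose a basis over a connected scheme $U$. By Lemma~\ref{lem:tensor}, for $V$ finite
\'etale over $U$, the map $M(V)\to(\uZ\otimes M)(V)$ is
\[
 \deg\colon\bigoplus_i\cA(U_i\times_UV)\longrightarrow\bigoplus_i\uZ(U_i\times_UV).
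\]
Its source is connective. Its target is discrete, and is a sheaf in $V$. The induced map on
$\pi_0$ is a local isomorphism, since every finite \'etale cover is locally split.
This proves~(1). Assertion~(2) follows by tensoring the $L$-equivalence of
Proposition~\ref{prop:unit} with $M$.
\end{proof}

\section{Proof of Theorem A}\label{sec:A}

For $X\in\Sm$, let $\Z^{\nr}(X)=a\Z[X]$ be the free abelian sheaf on $X$ for the
finite \'etale topology on $\Sm$. Define an additive category $\Cor^{\nr}(S)$,
with the same objects as $\Sm$, by
\[
 \Cor^{\nr}(U,X)=\Hom\bigl(\Z^{\nr}(U),\Z^{\nr}(X)\bigr)=\Z^{\nr}(X)(U).
\]
It is symmetric monoidal, because
$\Z^{\nr}(X)\otimes\Z^{\nr}(Y)=\Z^{\nr}(X\times Y)$. Over a field, this is the
category described in the introduction.

\begin{lemma}\label{lem:nr}
If $S=\Spec k$, then $\Cor^{\nr}(S)$ is the subcategory of $\Cor(k)$ spanned by the
unramified elementary correspondences.
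\end{lemma}

\begin{proof}
The presheaf $\Cor(-,X)$ is an \'etale sheaf \cite[Lemma 6.2]{MVW}, and the graph
map $\Z[X]\to\Cor(-,X)$ is injective on connected schemes. Hence $\Z^{\nr}(X)$ is a
subsheaf of $\Cor(-,X)$. These inclusions respect composition and products, since
they do so on graphs.

Let $U$ be connected, and take $(U_i,x_i)$ as in \eqref{eq:orbits}. By
\eqref{eq:sheafify}, the group $\Z^{\nr}(X)(U)$ is free on the traces of the $x_i$.
The trace of $x_i$ is the direct image of the fundamental cycle under the finite
morphism $U_i\to U\times X$. Over a connected Galois cover splitting $U_i$, the
conjugates of $x_i$ are pairwise distinct. As $X$ is separated, they are distinct
at the generic point. So $U_i$ is birational to its image, and is the normalization
of that image.

Conversely, let $Z\subset U\times X$ have normalization $V$ finite \'etale over
$U$. The conjugates of $V\to X$ are distinct at the generic point. Hence $V\to X$
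is isomorphic to one of the $x_i$.
\end{proof}

Let $\mathscr D$ be the derived $\infty$-category of additive presheaves on
$\Cor^{\nr}(S)$. Equivalently, it is the $\infty$-category of additive presheaves
of spectra. We obtain $\DM^{\nr}(S)$ by localizing $\mathscr D$ at Nisnevich
distinguished squares and at the projections $X\times\A^1\to X$, and then
inverting $T$.

Let $\cP'$ be the category defined like $\cP$, with $\Sm$ in place of $\Aff$.
Lemma~\ref{lem:tensor} and Theorem~\ref{thm:hurewicz}(1) hold in $\cP'$, because
their proofs do not use affineness. We need the following case of
\cite[Theorem 1.1]{BMackey}, in which the group is trivial: inverting $T$ in the category of motivic
spaces with finite \'etale transfers over $S$ gives $\SH(S)$. As $T$ is a
simplicial suspension, this says that the canonical functor is a symmetric monoidal equivalence
\begin{equation}\label{eq:bachmann}
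 \SH(S)\xrightarrow{\ \simeq\ }(L_{\mathrm{mot}}\cP')[T^{-1}].
\end{equation}

\begin{proposition}\label{prop:modules}
There is a symmetric monoidal equivalence
$\operatorname{Mod}_{\uZ}(\cP')\simeq\mathscr D$ taking $\uZ\otimes h(X)$ to
$\Z^{\nr}(X)$.
\end{proposition}

\begin{proof}
Send a span $U\leftarrow V\xrightarrow{g}X$ to the trace of $g$ in
$\Z^{\nr}(X)(U)$. This is a symmetric monoidal functor $\rho$ from spans to
$\Cor^{\nr}(S)$, as one checks after splitting the covers involved. It induces a
symmetric monoidal left adjoint $\rho_!\colon\cP'\to\mathscr D$. The right adjoint
$\rho^*$ is restriction, and takes the unit to $\uZ$. Thus $\uZ$ is a commutative
algebra, and $\rho_!$ factors through $\uZ$-modules.

The resulting functor takes the compact generators $\uZ\otimes h(X)$ to the compact
generators $\Z^{\nr}(X)$. On mapping spectra between generators, it induces the maps
$(\uZ\otimes h(X))(U)\to\Z^{\nr}(X)(U)$. These are equivalences by
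Theorem~\ref{thm:hurewicz}(1), because $a\pi_0h(X)=\Z^{\nr}(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Motivic localization and inversion of $T$ commute with passage to modules over a
commutative algebra. By \eqref{eq:bachmann} and Proposition~\ref{prop:modules},
$\DM^{\nr}(S)$ is therefore the category of modules over the image of $\uZ$ in
$\SH(S)$. It suffices to prove that $\cA\to\uZ$ is a $p$-local motivic equivalence
in $\cP'$.

Let $i^*\colon\cP'\to\cP$ be restriction, and let $i_!$ be its left adjoint. The
functor $i_!$ takes $h(X)$ to $h(X)$, so it takes $L$-equivalences to $p$-local
$\A^1$-equivalences. By Proposition~\ref{prop:unit}, $\cA\to i_!i^*\uZ$ is such an
equivalence.

The resolution \eqref{eq:bar} exists in $\cP'$ as well. By \eqref{eq:monad}, it is
compatible with $i^*$. Hence the counit $i_!i^*\uZ\to\uZ$ is the realization of the
morphisms
\[
 h(i_!i^*B\cG_j)\longrightarrow h(B\cG_j),
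\]
where $i_!$ and $i^*$ now denote left Kan extension and restriction for presheaves
of spaces. The map $i_!i^*B\cG_j\to B\cG_j$ is an equivalence on affine schemes.
It is a Zariski local equivalence, since every object of $\Sm$ has a finite affine
cover with affine intersections. Thus the counit is a motivic equivalence, and
$\SH(S)_{(p)}\simeq\DM^{\nr}(S)_{(p)}$.

Finally, let $S=\Spec k$. The composite $\SH(k)\to\DM^{\nr}(k)\to\DM(k)$ preserves
colimits, is symmetric monoidal, and extends the graph functor $\Sm/k\to\Cor(k)$.
So it is the canonical functor.
\end{proof}

\begin{remark}\label{rem:ell}
Let $k$ be algebraically closed and let $\ell\ne p$ be a prime. By \cite{WO}, the
endomorphism spectrum of the unit of $\SH(k)_{(\ell)}$ is the $\ell$-local
topological sphere spectrum. This is not an Eilenberg--Mac Lane spectrum. Hence no
description by complexes, such as Theorem~\ref{thm:A} or~\ref{thm:B}, can hold at
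$\ell$.
\end{remark}

\section{The Hurewicz theorem for framed motives}\label{sec:B}

Fix $X\in\Sm$. Voevodsky's framed correspondences have no strict finite \'etale
transfers, because a transfer destroys the embedding of the support. We enlarge
them just enough to obtain transfers, while keeping a discrete set of generators.

\subsection{Immersed framed correspondences}
For $U\in\Aff$, consider triples $(W,\varphi,g)$ of the following kind. The scheme $W$ is
affine and is equipped with an \'etale morphism $\pi\colon W\to\A^n_U$. The
morphisms $\varphi\colon W\to\A^n$ and $g\colon W\to X$ are such that the
\emph{support} $Z=\varphi^{-1}(0)$ is finite over $U$. The scheme $Z$ is cut out by
$n$ equations in a smooth $U$-scheme of relative dimension $n$. So it is finite
syntomic, and in particular finite locally free, over $U$.

A morphism of triples is a morphism over $\A^n_U$ compatible with $\varphi$ and
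$g$. It is a \emph{refinement} if it is an isomorphism on supports. Inverting all
arrows in the category of triples and refinements gives the groupoid of
\emph{germs}. A morphism of germs is an isomorphism between the henselizations along
the supports, compatible with $\pi$, $\varphi$ and $g$.

A germ is \emph{embedded} if $Z\to\A^n_U$ is a closed immersion. Embedded germs have
no nontrivial automorphisms. Their isomorphism classes form the set $\Fr_n(U,X)$ of
\cite{GP}, because affine \'etale neighbourhoods are cofinal. The presheaf
$\Fr_n(-,X)$ is a sheaf for the finite \'etale topology. Indeed, supports descend,
henselization commutes with finite base change, and morphisms to $\A^n\times X$
descend.

For $f\colon V\to U$ finite \'etale, pullback of triples has a left adjoint
$f_\sharp$. It is given by composing $\pi$ with $\A^n_V\to\A^n_U$, and it commutes
with base change. The categories of triples therefore form a presheaf on $\Span$
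\cite[\S11]{Bar}. Both pullback and $f_\sharp$ preserve refinements, so the
groupoids of germs also form a presheaf on $\Span$.

\begin{definition}
Let $\cS_n(U,X)$ be the groupoid of those germs which become disjoint unions of
embedded germs over some finite \'etale covering of $U$.
\end{definition}

This condition is preserved by pullback. It is also preserved by $f_\sharp$, as one
sees after splitting $f$. Sectionwise group completion thus defines an object
$M_n=\cS_n(-,X)^{\mathrm{gp}}\in\cP$. An embedded germ with disconnected support is
the disjoint union of its parts. So there is a natural homomorphism
$\ZF_n(-,X)\to\pi_0M_n$.

\begin{lemma}\label{lem:perm}
The object $M_n$ is a permutation presheaf, and $a\ZF_n(-,X)\cong a\pi_0M_n$.
\end{lemma}

\begin{proof}
Let $U$ be connected, and let $Z$ be finite locally free over $U$. As $V$ runs
through the pointed connected Galois covers of $U$, the sets $\pi_0(Z\times_UV)$
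have at most $\deg Z$ elements, and their transition maps are surjective. They
stabilize to a finite $\pi_1(U)$-set. Let $Z^\natural$ be the corresponding finite
\'etale $U$-scheme. The canonical morphism $Z\to Z^\natural$ is initial among
$U$-morphisms to finite \'etale $U$-schemes. Its formation commutes with base
change along morphisms of finite \'etale $U$-schemes.

Let $V'$ be finite \'etale over $U$. Call an embedded germ over $V'$
\emph{primitive} if $Z^\natural\to V'$ is an isomorphism. Primitive germs form a
subsheaf $C$ of $\Fr_n(-,X)$ on finite \'etale $U$-schemes.

Let $V$ be finite \'etale over $U$, and let $c\in\cS_n(V,X)$ have support $Z$. Put
$V'=Z^\natural$, and let $f\colon V'\to V$ be the induced morphism. Since $f$ is
\'etale, $Z\to V'$ extends uniquely to a $V$-morphism from the henselization of $W$
along $Z$. This writes $c$ canonically as $f_\sharp c'$ for a germ $c'$ over $V'$.

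We claim that $c'$ is embedded. Pass to a connected Galois cover of $U$ over which
$V$ and $V'$ split and $c$ is a disjoint union of embedded germs. On each sheet of
$V'$, the germ $c'$ is then a connected component of $c$, and so is embedded. The
claim follows by descent of closed immersions. Thus $c'$ is primitive.

Conversely, if $c'\in C(V')$, then $f_\sharp c'$ lies in $\cS_n(V,X)$, and the
construction above recovers $(V',c')$. We obtain an equivalence of symmetric
monoidal groupoids
\begin{equation}\label{eq:primitive}
 \{(V',c'):V'\to V\text{ finite \'etale},\ c'\in C(V')\}
 \xrightarrow{\ \simeq\ }\cS_n(V,X).
\end{equation}

The sheaf $C$ is a disjoint union of sheaves represented by connected covers $U_i$
of $U$. Let $x_i\in C(U_i)$ be the tautological sections. The left hand side of
\eqref{eq:primitive} is the direct sum over $i$ of the groupoids of finite \'etale
schemes over $U_i\times_UV$. The group completion of \eqref{eq:primitive} is
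$\theta_{\cA}$. So $(U_i,x_i)$ is a basis of $M_n$.

Finally, take the colimit over pointed connected Galois covers $V$ of $U$. Every
germ in $\cS_n(V,X)$ eventually becomes a sum of primitive germs, in a unique way.
Hence both $\varinjlim\ZF_n(V,X)$ and $\varinjlim\pi_0M_n(V)$ are the free abelian
group on $\varinjlim C(V)$. The second assertion follows from \eqref{eq:sheafify}.
\end{proof}

\subsection{Separating the support}
The suspension $\Sigma$ replaces $W$ by $W\times\A^1$ and appends the new
coordinate to both $\pi$ and $\varphi$. Put $\cS(-,X)=\varinjlim_n\cS_n(-,X)$. The
next argument uses the contractibility of a space of embeddings, as in the
comparison of the different kinds of framings in \cite[\S2]{EHKSY1}.

\begin{lemma}\label{lem:embed}
For every $U\in\Aff$, the inclusion
$\iota\colon C_*\Fr(U,X)\to C_*\cS(U,X)$ induces an isomorphism on integral
homology.
\end{lemma}

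\begin{proof}
We omit $X$ from the notation. Let $E_{n,m}$ be the presheaf of groupoids of pairs
$(c,u)$. Here $c=(W,\varphi,g)$ lies in $\cS_n$, and $u$ is a germ along the
support of a morphism $W\to\A^m$. Define $\kappa\colon E_{n,m}\to\cS_{n+m}$ by
giving $W\times\A^m$ the \'etale map, framing and target map
\[
 (w,s)\mapsto(\pi(w),s+u(w)),\qquad(w,s)\mapsto(\varphi(w),s),\qquad
 (w,s)\mapsto g(w).
\]
Then $\kappa(c,0)=\Sigma^mc$. Let $E^\circ_{n,m}\subset E_{n,m}$ consist of the
pairs for which $(\pi,u)$ is a closed immersion on the support. The map $\kappa$
takes $E^\circ_{n,m}$ into $\Fr_{n+m}$.

Let $E^\circ_n$ be the colimit of the $E^\circ_{n,m}$ under $u\mapsto(u,0)$. We
obtain maps
\[
 \Fr_n\xrightarrow{\ c\mapsto(c,0)\ }E^\circ_n,\qquad
 \kappa\colon E^\circ_n\to\Fr,\qquad q\colon E^\circ_n\to\cS_n,
\]
where $q$ forgets $u$. The composite of the first two is the stabilization map.
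The family $\kappa(c,tu)$, $t\in\A^1$, is a homotopy between $\iota\kappa$ and the
composite of $q$ with stabilization.

We claim that $q$ is an $\A^1$-equivalence. Fix $V\in\Aff$ and $c\in\cS_n(V)$. The
pullback of $q$ to $V$ is the presheaf of finitely supported sequences $u$ of germs
of functions such that $(\pi,u)$ embeds the support of the pullback of $c$. Since
$W$ is affine of finite type, there is such a sequence $u_0$ over $V$, of length $m\geq1$,
say. Let $\sigma$ shift sequences by $m$ places. Consider the three homotopies
\begin{equation}\label{eq:contraction}
 (1-t)u+t\,\sigma u,\qquad \sigma u+tu_0,\qquad (1-t)\sigma u+u_0.
\end{equation}
The linear map $(1-t)+t\sigma$ is injective on every fiber over $\A^1$. So it is a
closed immersion on each finite-dimensional coordinate subspace, and the first
homotopy preserves embeddings. The second retains $u$ among its coordinates, and
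the third retains $u_0$. Together they contract the pullback of $q$ onto the
section $u_0$. This proves the claim.

Write $H(-)$ for the homology of $C_*(-)(U)$. Put
$k_n=\kappa_*q_*^{-1}\colon H(\cS_n)\to H(\Fr)$. We have shown that $\iota_*k_n$ is
the stabilization map of $H(\cS_n)$. We have also shown that the composite of $k_n$ with
$H(\Fr_n)\to H(\cS_n)$ is the stabilization map of $H(\Fr_n)$. Homology commutes
with the colimit over $n$. So the first identity makes $\iota_*$ surjective, and the
second makes it injective.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For a finite pointed set $K$, let $X\otimes K$ be the disjoint union of copies of
$X$ indexed by $K\smallsetminus\{*\}$. By definition, $M_{\fr}(X)(U)$ is the Segal
spectrum of the $\Gamma$-space $K\mapsto C_*\Fr(U,X\otimes K)$. Apply
Lemma~\ref{lem:embed} to each $X\otimes K$. It shows that the map to the
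$\Gamma$-space $K\mapsto C_*\cS(U,X\otimes K)$ is a homology isomorphism at every
$K$. It is then a homology isomorphism on each space of the Segal spectra, and
hence a stable equivalence.

An object of $\cS_n(V,X\otimes K)$ is a family of objects of $\cS_n(V,X)$ indexed
by $K\smallsetminus\{*\}$. Thus $K\mapsto\cS_n(V,X\otimes K)$ is the $\Gamma$-space
of the symmetric monoidal groupoid $\cS_n(V,X)$, and its Segal spectrum is
$M_n(V)$. Consequently
\[
 M_{\fr}(X)(U)\xrightarrow{\ \simeq\ }\varinjlim_nC_*M_n(U).
\]
By Lemma~\ref{lem:perm} and Theorem~\ref{thm:hurewicz}, each map
$C_*M_n(U)\to C_*a\ZF_n(U,X)$ is a $p$-local equivalence. These maps are given by
truncation and sheafification, so they commute with suspension. The functor $a$
commutes with filtered colimits. Taking the colimit over $n$ gives the required
equivalence. It is induced by sending a framed correspondence to its class in
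$a\ZF$, so it is the linearization map.
\end{proof}

\begin{corollary}\label{cor:stems}
Let $k_0$ be a perfect field of characteristic $p$, let $X\in\Sm/k_0$, and let
$k/k_0$ be any field extension. Then, for all $n$,
\[
 \pi_{n,0}(\Sigma^\infty_TX_+)(k)\otimes\Z_{(p)}\cong
 H_n\bigl(a\ZF(\Delta^\bullet_k,X_k)\bigr)\otimes\Z_{(p)}.
\]
\end{corollary}

\begin{proof}
Over a perfect field, the Nisnevich homotopy sheaves of $M_{\fr}(X)$ are the
sheaves $\pi_{*,0}(\Sigma^\infty_TX_+)$. This is proved in \cite{GP}, and in
\cite{EHKSY1} for finite fields as well. The field $k$ is a filtered colimit of
smooth $k_0$-algebras. So by continuity
$\pi_{n,0}(\Sigma^\infty_TX_+)(k)=\pi_nM_{\fr}(X_k)(\Spec k)$. Now apply
Theorem~\ref{thm:B} over $k$.
\end{proof}

Replacing $X$ by $X\times\mathbb G_m^{q}$ and passing to a direct summand gives the
groups of weight $-q$.

Bachmann and Hopkins \cite{BH} prove that
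\begin{equation}\label{eq:BH}
 \pi_{*,*}(\mathbf 1^\wedge_p)(k)\cong
 \operatorname{Ext}_{BP_*BP}(BP_*,BP_*)\otimes_{\Z[\eta]}K^{MW}_*(k)^\wedge_p.
\end{equation}
By Corollary~\ref{cor:stems}, the weight zero part of this ring is the homology of
the derived $p$-completion of $a\ZF(\Delta^\bullet_k,\mathrm{pt})$. In this sense
the Adams--Novikov $E_2$-term occurs in the homology of a complex of algebraic
cycles.

\begin{remark}
Theorem~\ref{thm:B} shows that the sheafification map $\ZF\to a\ZF$ provides a
$p$-local retraction of the usual Hurewicz map
$M_{\fr}(X)(U)\to C_*\ZF(U,X)$. The target of that map is the smash product of
$M_{\fr}(X)(U)$ with the Eilenberg--Mac Lane spectrum $H\Z$
\cite[Theorem 1.2]{GNP}. So sheafification removes precisely the extra classes
contributed by $\pi_{>0}(H\Z\wedge H\Z)$.
\end{remark}

\begin{remark}\label{rem:cancel}
Over a field, the unit $\uZ$ of the effective category of unramified motives is
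already motivically local. Its value on a smooth connected scheme is $\Z$. If
cancellation held $p$-locally, Theorem~\ref{thm:A} would give
$\pi_{*,0}(\mathbf 1)(F)_{(p)}=\Z_{(p)}$ for every function field $F$ of a smooth
variety. For $p=2$ this contradicts Morel's isomorphism
$\pi_{0,0}(\mathbf 1)(F)=GW(F)$ when $F$ is imperfect. For odd $p$ it contradicts
\eqref{eq:BH}, because $\alpha_1\otimes K^M_{p-1}(F)\neq0$ when $F$ has
transcendence degree at least $p-1$.
\end{remark}

\section{Cycle complexes for $K$-theory and cobordism}\label{sec:C}

Let $\mathcal F(U)$ be the groupoid of finite locally free $U$-schemes, or the
groupoid of finite syntomic $U$-schemes. Accordingly, let $\mathcal Z$ be $\ZH$ or
$\ZH^{\mathrm{lci}}$.

\begin{theorem}\label{thm:hilb}
For every $U\in\Aff$, there is a natural zigzag of stable equivalences
\[
 \bigl(C_*\mathcal F^{\mathrm{gp}}\bigr)(U)_{(p)}\simeq
 a\mathcal Z(\Delta^\bullet\times U)\otimes\Z_{(p)}.
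\]
\end{theorem}

\begin{proof}
Let $\mathcal H_n(U)$ be the groupoid of pairs $(Z,u)$, with $Z\in\mathcal F(U)$ and
$u\colon Z\to\A^n$, that satisfy the following condition: over a finite \'etale
covering of $U$, the scheme $Z$ is a disjoint union of pieces, each of which is embedded by
$u$ in the relative affine space. Composition with finite \'etale morphisms makes
$\mathcal H_n$ a presheaf on $\Span$.

The proof of Lemma~\ref{lem:perm} applies to $\mathcal H_n$, and there is now no
neighbourhood to extend over. Namely, the factorization through $Z^\natural$ writes
each object uniquely as the transfer of a primitive embedded one, and these form a
sheaf of sets. So $\mathcal H_n^{\mathrm{gp}}$ is a permutation presheaf, and
$\varinjlim_na\pi_0\mathcal H_n^{\mathrm{gp}}=a\mathcal Z$. Put
$\mathcal H=\varinjlim_n\mathcal H_n$. By Theorem~\ref{thm:hurewicz}, the map
$C_*\mathcal H^{\mathrm{gp}}\to C_*a\mathcal Z$ is a $p$-local equivalence.

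It remains to show that the forgetful map $\mathcal H\to\mathcal F$ is an
$\A^1$-equivalence, since group completion commutes with $C_*$. Fix $V\in\Aff$
and $Z\in\mathcal F(V)$, and choose a closed immersion $u_0\colon Z\to\A^m_V$. The
first two homotopies in \eqref{eq:contraction} keep every embedded piece embedded,
and the third embeds all of $Z$. Hence they contract
$\mathcal H\times_{\mathcal F}V$ onto the section $u_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We may assume that $S=\Spec R$ is connected. By \cite{HJNTY}, the map from finite
locally free schemes to vector bundles becomes an $\A^1$-equivalence after group
completion. So in the first case $C_*\mathcal F^{\mathrm{gp}}(S)$ is the
realization of the connective $K$-theory of $\Delta^\bullet_R$. This is $K(R)$,
because $R$ is regular. Theorem~\ref{thm:hilb} gives the first isomorphism.

By \cite{EHKSY2}, over a perfect field the infinite loop space
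$\Omega^\infty_T\mathrm{MGL}$ is the Zariski localization of
$C_*\mathcal F^{\mathrm{gp}}$, where $\mathcal F$ is the presheaf of finite
syntomic schemes. Apply this over $\F_p$, and evaluate at $k$ by continuity. We get
$\pi_{n,0}(\mathrm{MGL})(k)=\pi_nC_*\mathcal F^{\mathrm{gp}}(\Spec k)$.
Theorem~\ref{thm:hilb} for $S=\Spec k$ gives the second isomorphism.
\end{proof}

\end{document}
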